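\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prp}{Proposition}
\newtheorem{rmk}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator*{\argmin}{arg\,min}

\begin{document}

\title{Polynomial-time Reduced-rank Tensor Estimation\\ under Arbitrary Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Low-rank tensors are often observed with errors that are dependent, biased or related to the signal, so that little is known about them beyond their spectral norm. In order $k$ and dimension $d$, existing polynomial-time methods then need the signal to exceed this norm by a factor of about $d^{(k-2)/2}$, whereas $d^{(k-2)/4}$ is enough for Gaussian noise. We close this gap. For every $\epsilon>0$ we give a polynomial-time penalized estimator that recovers a tensor of bounded multilinear rank under arbitrary noise, at the oracle rate, once the factor is of order $d^{(k-2)/4+\epsilon}$. Under the tensor PCA conjecture the exponent cannot be lowered. The estimator also solves low-rank tensor regression under a restricted isometry condition alone. For orthogonal decomposition of third-order tensors with comparable weights and any rank, we raise the tolerated noise level from $d^{-1/2}$ to $d^{-1/4-\epsilon}$.

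\vspace{0.5cm}
\noindent\textbf{Short title:} Tensor estimation under arbitrary noise
\end{abstract}

\section{Introduction}

A topic model can be fitted by counting how often triples of words appear together in a document. After a linear transformation the expected counts form a sum of orthogonal rank-one tensors, one for each topic, and the topics are found by decomposing this sum (Anandkumar et al., 2014). The observed tensor differs from the ideal one because the sample is finite, the transformation is estimated, and the model is only approximately true. These errors are not independent across entries, and they depend on the topics themselves. One therefore wants a guarantee that involves only the size of the error.

We consider the model
\begin{equation}\label{eqn:model}
Y=X+E,\qquad X,E\in(\R^d)^{\otimes k},
\end{equation}
where the order $k\ge 3$ is fixed, $X$ has low rank, and $E$ is arbitrary. We identify a tensor with a multilinear form and measure the noise by its spectral norm
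$$\|E\|=\max\{E(x_1,\ldots,x_k):\|x_1\|=\cdots=\|x_k\|=1\}.$$
The Frobenius norm is written $\|\cdot\|_F$.

For matrices, the truncated singular value decomposition has error $O(\sqrt r\|E\|)$ for every signal of rank $r$ and every $E$. Bounds of this type underlie the theory of reduced-rank regression (Bunea et al., 2011). For tensors, rank-constrained least squares has a similar guarantee but is NP-hard (Hillar and Lim, 2013). The price of polynomial running time is well understood when $E$ has independent standard Gaussian entries. Then $\|E\|$ is of order $\sqrt d$, and efficient methods succeed at signal strength about $d^{k/4}$, that is, $d^{(k-2)/4}\|E\|$ (Montanari and Richard, 2014; Hopkins et al., 2015; Zhang and Xia, 2018). It is widely conjectured that this is optimal.

Much less is known when only $\|E\|$ is controlled. For orthogonal decomposition with $k=3$, the robust power method of Anandkumar et al.\ (2014) needs a signal of order $d\|E\|$, which Wang and Anandkumar (2016) reduced to $\sqrt d\|E\|$. Ma et al.\ (2016) and Schramm and Steurer (2017) measure the noise by the operator norm of an unfolding, which for $k=3$ can be as large as $\sqrt d\|E\|$. The sharp deterministic bounds of Luo et al.\ (2021) assume a good initial value. In tensor regression, Rauhut et al.\ (2017) proved convergence of iterative hard thresholding under restricted isometry, but only with a further assumption on the iterates. The same obstacle appears in algorithms for the spectral norm itself, whose ratio is $d^{(k-2)/2}$ up to logarithms (He et al., 2010; Bhattiprolu et al., 2017; Hsieh et al., 2024). Hopkins and Tiegel (2026) obtained a polynomial improvement for the special case of $2\to q$ matrix norms. To our knowledge, it has remained open whether any efficient method for (\ref{eqn:model}) can beat the factor $d^{(k-2)/2}$ by a power of $d$, even for a signal of rank one.

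We show that arbitrary noise costs no more than Gaussian noise of the same spectral norm, up to a factor $d^\epsilon$. Our penalty is the sum-of-squares relaxation of the nuclear norm, which Barak and Moitra (2016) used for tensor completion. Its dual norm is usually bounded by random matrix arguments, and these are not available here. We bound it instead by the spectral norms of tensor powers of $E$, and then apply a recent multiplicativity theorem of Guo et al.\ (2026).

Section 2 defines the estimator and gives its error bound, its oracle property and its extension to regression. These bounds deteriorate as the rank grows, so Section 3 develops a separate procedure for orthogonal tensors whose rank may equal $d$. Section 4 uses two examples to examine the sharpness of the exponent, and Section 5 discusses limitations. The longer proofs are in the appendices.

\section{Penalized Estimation with Sum-of-squares Norms}

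\subsection{Setup and Choice of Penalty}

Let $T_{(i)}$ be the $d\times d^{k-1}$ unfolding of $T$ along mode $i$. Let $\calM_r$ be the set of tensors whose unfoldings all have rank at most $r$. It contains every sum of $r$ rank-one tensors. Choosing orthonormal bases in $k-1$ of the modes writes any $D\in\calM_{2r}$ as $\sum_\alpha c_\alpha U_\alpha$, with at most $(2r)^{k-1}$ orthonormal rank-one tensors $U_\alpha$. With $\rho=(2r)^{(k-1)/2}$ we therefore have
\begin{equation}\label{eqn:dual}
\sum_\alpha|c_\alpha|\le\rho\|D\|_F,\qquad |\la E,D\ra|\le\rho\|E\|\,\|D\|_F .
\end{equation}

Consider polynomial functions of $x=(x_1,\ldots,x_k)$ on the product of $k$ unit spheres in $\R^d$. A \emph{pseudo-expectation of level} $\ell\ge k$ is a linear functional $L$ on those of degree at most $2\ell$, with $L(1)=1$ and $L(f^2)\ge0$ whenever $f$ has degree at most $\ell$. Let $K_\ell$ be the set of all tensors $L(x_1\otimes\cdots\otimes x_k)$. It is compact, convex and symmetric about zero, and it contains every rank-one tensor of norm one. It defines the dual pair of norms
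$$N_\ell(Z)=\min\{c\ge0:Z\in cK_\ell\},\qquad S_\ell(T)=\max_{Z\in K_\ell}\la T,Z\ra .$$
Clearly $\|T\|\le S_\ell(T)$, and (\ref{eqn:dual}) gives $N_\ell(D)\le\rho\|D\|_F$ on $\calM_{2r}$. The basic step of our procedure is
\begin{equation}\label{eqn:prox}
\Psi_\lambda(W)=\argmin_Z\ \tfrac12\|W-Z\|_F^2+\lambda N_\ell(Z).
\end{equation}

The tuning parameter has to dominate $S_\ell(E)$, so we need a bound on this norm for all $E$. Regard $T^{\otimes t}$ as a tensor of order $k$ whose modes are copies of $(\R^d)^{\otimes t}$, and put $R(T)=\sup_{t\ge1}\|T^{\otimes t}\|^{1/t}$.

\begin{prp}\label{prp:main}
For every $k\ge3$ and $\epsilon>0$ there are $\ell$ and $C$, depending only on $k$ and $\epsilon$, such that for all $d$ and all $T\in(\R^d)^{\otimes k}$,
$$S_\ell(T)\le Cd^{\epsilon}R(T)\le 2^{k/4}Cd^{(k-2)/4+\epsilon}\|T\|.$$
\end{prp}
The proof is in Appendix A. For the rest of this section $\ell$ is the level given by the proposition.

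\subsection{Algorithm}

Let $H_r(W)$ be the truncated higher-order singular value decomposition, which projects each mode $i$ onto the $r$ leading left singular vectors of $W_{(i)}$. It satisfies $\|H_r(W)-W\|_F\le\sqrt k\,\|W-X\|_F$ for all $X\in\calM_r$ (De Lathauwer et al., 2000). Given $Y$, $r$ and an integer $J$, we proceed as follows.
\begin{enumerate}
\item For each $\lambda\in\{2^{-i}\|Y\|_F:0\le i\le J\}$, start from $X_0=0$ and compute
$$X_{j+1}=H_r\big(X_j+\Psi_\lambda(Y-X_j)\big),\qquad 0\le j<J.$$
\item Among the zero tensor and the $J+1$ resulting tensors $X_J$, let $\hat X=\hat X(Y)$ be the one closest to $Y$ in Frobenius norm.
\item Let $U_i$ be the projector onto the column space of $\hat X_{(i)}$. Apply $U_j$ to mode $j$ of $Y$ for all $j\ne i$, and let $V_i$ project onto the $r$ leading left singular vectors of the $i$-th unfolding of the result. Put $\tilde X=(V_1\otimes\cdots\otimes V_k)Y$.
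\end{enumerate}
Step 3 is one sweep of higher-order orthogonal iteration. No knowledge of $\|E\|$ is needed.

For fixed $\ell$, problem (\ref{eqn:prox}) is a semidefinite program of size $d^{O(\ell)}$. The set of pseudo-expectations is bounded, and the uniform distribution is a strictly feasible point. As is customary, we treat such programs and singular value decompositions as solved exactly in polynomial time.

\subsection{Error Analysis}

Write $\Gamma=C_0\,r^{(k-1)/2}d^{(k-2)/4+\epsilon}$, where $C_0$ is a sufficiently large constant depending on $k$ and $\epsilon$. Fix any numerical tolerance $\zeta>0$ and take $J=\lceil\log_2(2+\Gamma\|Y\|_F/\zeta)\rceil$. The running time is polynomial in $d$ and $J$. We refer to the following conditions.
\begin{itemize}
\item[(c1)] $X\in\calM_r$.
\item[(c2)] Every nonzero singular value of every $X_{(i)}$ is at least $2(\Gamma\|E\|+\zeta)$.
\end{itemize}
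Nothing else is assumed about $E$, which may be chosen with full knowledge of $X$ and of the algorithm.

\begin{thm}\label{thm:rate} (Error bound under arbitrary noise) Under (c1),
$$\|\hat X-X\|_F\le\Gamma\|E\|+\zeta .$$
\end{thm}

\begin{thm}\label{thm:oracle} (Oracle rate) Under (c1) and (c2), with $C_k$ depending only on $k$,
$$\|\tilde X-X\|_F\le C_k\,r^{(k-1)/2}\|E\| .$$
\end{thm}

\begin{rmk}
Projecting $Y$ onto the true singular subspaces of $X$ has worst-case error of order $r^{(k-1)/2}\|E\|$, so Theorem \ref{thm:oracle} matches an estimator that knows these subspaces. The usual bound for $H_r(Y)$ has $\sqrt r\,d^{(k-2)/2}$ in place of $\Gamma$. For small $\epsilon$, our bound is better by a power of $d$ whenever $r\le d^{1/2-c}$ with $c>0$.
\end{rmk}

Because the noise may depend on the signal, the estimator can be used inside an iteration. Consider the regression model $y=\calA X+w$, where $\calA$ is a known linear map into $\R^n$ and $w$ is arbitrary. Our only assumption on the design is restricted isometry.
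\begin{itemize}
\item[(c3)] For some $\delta\le1/(2\Gamma)$, we have $\big|\|\calA Z\|^2-\|Z\|_F^2\big|\le\delta\|Z\|_F^2$ for all $Z\in\calM_{3r}$.
\end{itemize}

\begin{thm}\label{thm:reg} (Regression) Let $X^{(0)}=0$ and $X^{(j+1)}=\hat X\big(X^{(j)}+\calA^*(y-\calA X^{(j)})\big)$. Under (c1) and (c3),
$$\|X^{(j)}-X\|_F\le2^{-j}\|X\|_F+2\Gamma\|\calA^*w\|+2\zeta .$$
\end{thm}
Here $\|\calA^*w\|$ is the tensor spectral norm. When $w=0$, every $X\in\calM_r$ is thus recovered to any desired accuracy. The three theorems are proved in Appendix B.

\section{Orthogonal Decomposition at Any Rank}

In the application that opened the paper, the rank usually equals the dimension, and the bounds above are not useful. Orthogonality makes up for this. We take $k=3$ and assume the following.
\begin{itemize}
\item[(o1)] $X=\sum_{i=1}^r\mu_ia_i^{\otimes3}$, where $r\le d$, the $a_i$ are orthonormal, and $1\le\mu_i\le\kappa$ for a constant $\kappa$.
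\item[(o2)] $\|E\|\le\eta\le d^{-1/4-\epsilon}$, where $\eta>0$.
\end{itemize}

The usual practice is to subtract each estimated component before looking for the next. At this noise level the errors can accumulate. If $d-1$ of the estimates are $a_i+\eta a_d$, then subtracting their cubes introduces the term $-(d-1)\eta^3a_d^{\otimes3}$, which overwhelms the last component when $\eta\gg d^{-1/3}$. We therefore leave $Y$ unchanged and exclude the components already found through constraints on the pseudo-expectation. Mu et al.\ (2017) used such constraints together with exact, and hence intractable, rank-one approximation. To extract a vector from the relaxation we use the Gaussian contraction of Ma et al.\ (2016) and Schramm and Steurer (2017).

\begin{thm}\label{thm:orth}
Fix $\epsilon>0$ and $\kappa\ge1$. There are constants $C,d_0$ and a randomized algorithm with the following property. Given $Y$, $r$ and $\eta$ satisfying (o1) and (o2) with $d\ge d_0$, it runs in time polynomial in $d$ and $\log(1/\eta)$. With probability at least $1-1/d$ it returns $\hat a_1,\ldots,\hat a_r$ such that, after relabelling,
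$$\max_{i\le r}\|\hat a_i-a_i\|\le C\eta .$$
\end{thm}
The algorithm and its analysis are in Appendix C.

\section{Two Examples}

\subsection{Gaussian Noise}

Let $Y=\mu a^{\otimes k}+G$, where $a$ is uniform on the sphere and $G$ has independent standard Gaussian entries. The tensor PCA conjecture says that if $\mu=d^{k/4-c}$ with $c>0$, then no polynomial-time algorithm finds a unit vector $u$ with $|\la u,a\ra|\to1$ in probability. Hopkins et al.\ (2017) and Kunisky et al.\ (2019) give evidence for it.

\begin{prp}\label{prp:lower}
Assume the tensor PCA conjecture and let $0<c<(k-2)/8$. Even for $r=1$, no polynomial-time estimator satisfies Theorem \ref{thm:rate} or Theorem \ref{thm:oracle} with $\Gamma=O(d^{(k-2)/4-2c})$. Likewise, Theorem \ref{thm:orth} fails if (o2) allows $\eta=d^{-1/4+2c}$.
\end{prp}
\textbf{Proof.} Take $\mu=d^{k/4-c}$ and $\zeta=1$. A covering argument gives $\|G\|=O_p(\sqrt d)$, so $\Gamma\|G\|+\zeta=o_p(\mu)$. Either theorem would then provide an estimate with error $o_p(\mu)$, and the leading left singular vector of its first unfolding would recover $a$. For the last claim, apply the algorithm to $Y/\mu$, whose noise has norm $O_p(d^{-1/4+c})$. \hfill$\Box$

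\subsection{Random Designs}

Suppose $\sqrt n\,\calA$ has independent standardized subGaussian entries. Rauhut et al.\ (2017) showed that the inequality in (c3) holds with high probability once $n\ge C\delta^{-2}(r^k+dr)$. For bounded $r$, Theorem \ref{thm:reg} therefore applies when $n$ is of order $d^{k/2+2\epsilon}$, simultaneously for all $X\in\calM_r$. Luo and Zhang (2024) give low-degree evidence that about $d^{k/2}$ observations are needed even for a single signal and a Gaussian design. This suggests that the exponent in (c3) is also sharp, although we do not prove a reduction.

\section{Conclusion and Discussion}

For signals of bounded rank, the factor $d^{(k-2)/4}$ that separates statistical from computational feasibility under Gaussian noise is, up to $d^\epsilon$, sufficient under every noise. The same holds for orthogonal third-order tensors of any rank with comparable weights. All the upper bounds are unconditional. Only their optimality rests on a conjecture.

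The results concern polynomial time, and we do not claim a practical method. The level $\ell$ is obtained by contradiction, so the proof gives no explicit bound on it as a function of $\epsilon$. It would be useful to have such a bound, and to replace the semidefinite programs by spectral computations. We have not determined the best dependence on $r$ in Theorem \ref{thm:rate}, or on $\kappa$ in Theorem \ref{thm:orth}.

\section*{Appendix A: Proof of Proposition \ref{prp:main}}

We begin with the second inequality. For an operator $M$ on a tensor product of at least two finite-dimensional complex Hilbert spaces, let $h_{\rm sep}(M)$ be the maximum of $\la z,Mz\ra$ over unit product vectors $z$. Theorem 1 of Guo et al.\ (2026), who also report independent work of Nilsson, implies that
\begin{equation}\label{eqn:gyz}
h_{\rm sep}(M^{\otimes t})\le h_{\rm sep}(M)^{t/2}\qquad\mbox{whenever }0\preceq M\preceq I .
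\end{equation}
Here the $t$ copies of each space are grouped into one factor.

Let $T\neq0$ and $s=\|T_{(1)}\|_\op$, and apply (\ref{eqn:gyz}) to $M=T_{(1)}^\top T_{(1)}/s^2$ on the last $k-1$ modes. Splitting complex vectors into real and imaginary parts gives $h_{\rm sep}(M)\le2^k\|T\|^2/s^2$. Also $h_{\rm sep}(M^{\otimes t})\ge\|T^{\otimes t}\|^2/s^{2t}$. Hence $R(T)^2\le2^{k/2}s\|T\|$. For a unit vector $u$, the tensor $T(u,\cdot,\ldots,\cdot)$ consists of $d^{k-2}$ fibers of length at most $\|T\|$. Thus $s\le d^{(k-2)/2}\|T\|$, and the second inequality follows.

The first inequality is proved by contradiction. We turn a sequence of counterexamples into a single point over an ordered field, where sizes are measured by exponents of $d$. We then restrict tensor powers of $T$ to smaller and smaller subspaces, until the value at that point can be bounded by a Frobenius norm.

Suppose the inequality fails for some $k$ and $\epsilon$. Then for every $\ell\ge k$ there are $d=d_\ell$, a tensor $T=T_\ell$ with $\|T\|_F=1$, and a pseudo-expectation $L=L_\ell$ of level $\ell$, such that
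\begin{equation}\label{eqn:counter}
\beta:=L(T(x))>\ell\, d^{\epsilon}R(T).
\end{equation}
Since $\beta\le1$ and $R(T)\ge d^{-k/2}$, we have $d_\ell\to\infty$. From now on all objects are sequences indexed by $\ell$, and the index is suppressed. Parameters such as $t,m,J,\theta,\tau$ do not depend on $\ell$.

Call a scalar, vector or tensor \emph{admissible} if, for some $C$ and all large $\ell$, it has at most $d^C$ entries, each given on the product of spheres by a polynomial of degree at most $C$ with coefficients bounded by $d^C$. Call it \emph{constant} if in addition it does not depend on $x$. The admissible scalars form a commutative ring $\mathcal R$. Let $\Sigma\subset\mathcal R$ consist of those that, for some $C$ and all large $\ell$, are sums of squares of polynomial functions of degree at most $C$. Then $\Sigma$ is a preordering, that is, it contains all squares and is closed under sums and products.

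For every monomial $q$, the function $1-q^2$ is a sum of squares on the product of spheres, of the same degree as $q^2$. So for each $f\in\mathcal R$ there is a $C$ with $d^{2C}-f^2\in\Sigma$, and $|L(f)|\le d^C$ for large $\ell$.

\begin{lem}\label{lem:val}
There is a map $v:\mathcal R\to[-\infty,\infty)$ with the following properties.
\begin{itemize}
\item[(i)] $v(fg)=v(f)+v(g)$, $v(f+g)\le\max\{v(f),v(g)\}$, and $v(d^q)=q$ for real $q$.
\item[(ii)] If $f\in\Sigma$ and $g-f\in\Sigma$, then $v(f)\le v(g)$.
\item[(iii)] $v(T(x))\ge v(R(T))+\epsilon/2$.
\end{itemize}
\end{lem}
\textbf{Proof of Lemma \ref{lem:val}.} Put $F=T(x)$ and $c=\beta^2d^{-\epsilon}\le1$. We claim that the preordering $\Sigma+(F^2-c)\Sigma$ does not contain $-1$. Otherwise $s_1(c-F^2)=1+s_0$ with $s_0,s_1\in\Sigma$. Let $m$ be a power of two and $a_j=L(s_1F^{2j})$. For large $\ell$ and all $j\le m$ we have $a_{j+1}\ge0$ and
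$$ca_j-a_{j+1}\ge L(F^{2j})\ge0 .$$
Together with repeated use of the Cauchy--Schwarz inequality for $L$, this gives
$$\beta^{2m}\le L(F^{2m})\le ca_m\le c^{m+1}a_0 .$$
So $d^{\epsilon m}\le a_0\le d^C$, where $C$ does not depend on $m$. This is false for $m>C/\epsilon$, which proves the claim.

A preordering that does not contain $-1$ is contained in an ordering. This fact goes back to Krivine; see Marshall (2008, Section 2.5). Thus there is a ring homomorphism $\varphi$ from $\mathcal R$ to an ordered field that is nonnegative on $\Sigma$ and on $F^2-c$. Define
$$v(f)=\inf\{q\in\R:|\varphi(f)|\le\varphi(d^q)\}.$$
The map $q\mapsto\varphi(d^q)$ is positive and takes sums to products. Also $\varphi(d^q)\ge2$ for $q>0$, because $d\to\infty$. Properties (i) and (ii) follow. Finally $2v(F)\ge v(c)=2v(\beta)-\epsilon$, and (\ref{eqn:counter}) gives (iii). \hfill$\Box$

\medskip
For an admissible vector or tensor $W$, write $v(W)=\frac12v(\|W\|_F^2)$. Lagrange's identity and (ii) give
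\begin{equation}\label{eqn:cs}
v(\la W,W'\ra)\le v(W)+v(W').
\end{equation}
Similarly, $v(W^\top AW)\le v(W^\top BW)$ for constant matrices $0\preceq A\preceq B$.

A \emph{state} consists of an integer $t\ge1$, constant orthogonal projectors $P_1,\ldots,P_k$ on $(\R^d)^{\otimes t}$, and admissible vectors $W_i=P_iW_i$ with $v(T^{\otimes t}(W_1,\ldots,W_k))>-\infty$. Writing $Z=(P_1\otimes\cdots\otimes P_k)T^{\otimes t}$, we attach to it the numbers
$$b=\frac{v(Z(W_1,\ldots,W_k))-\sum_iv(W_i)}{t},\qquad h_i=\frac{v(\tr P_i)}t,\qquad p=\frac{v(Z)}t-\frac14\sum_ih_i .$$

By (\ref{eqn:cs}) we have $b\le v(Z)/t\le0$. Let $b^*$ be the supremum of $b$ over all states. The state with $t=1$, $P_i=I$ and $W_i=x_i$ shows that
\begin{equation}\label{eqn:bstar}
b^*\ge v(R(T))+\epsilon/2 .
\end{equation}
Each $P_i$ can also be viewed as a vector in $(\R^d)^{\otimes2t}$ of length $\sqrt{\tr P_i}$. This is the maximally entangled test vector used by Hayden and Winter (2008). Since $T^{\otimes2t}(P_1,\ldots,P_k)=\|Z\|_F^2$, we get $\|Z\|_F^2\le R(T)^{2t}\prod_i\sqrt{\tr P_i}$. Hence every state satisfies
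\begin{equation}\label{eqn:p}
p\le v(R(T)).
\end{equation}

Given a pair $(P,W)$ with $W=PW$ in $(\R^d)^{\otimes t}$, a \emph{filter} is an integer $m\ge1$ together with a constant orthogonal projector $Q\preceq P^{\otimes m}$ such that $v(QW^{\otimes m})>-\infty$. Its \emph{gain} and \emph{cost} are
$$g=\frac{m\,v(\tr P)-v(\tr Q)}{mt},\qquad e=\frac{2\{m\,v(W)-v(QW^{\otimes m})\}}{mt}.$$
Both are nonnegative. From $Q\preceq(\tr Q)I$ we get $v(\tr Q)>-\infty$, and then $\tr Q\le(\tr Q)^2$ gives $v(\tr Q)\ge0$. So $g\le1$, and in the same way $0\le h_i\le1$.

Fix $\tau>0$. Mode $i$ of a state is \emph{$\theta$-flat} if every filter for $(P_i,W_i)$ satisfies $g\le\theta e+\tau$. Flatness is preserved when $t,P_i,W_i$ are replaced by $mt,P_i^{\otimes m},W_i^{\otimes m}$.

\begin{lem}\label{lem:end}
If all modes of a state are $2$-flat, then $b\le p+k\tau/4$.
\end{lem}
\textbf{Proof of Lemma \ref{lem:end}.} Put $\omega_i=v(W_i)-t(h_i-\tau)/4$. Flatness says that every constant projector $Q\preceq P_i^{\otimes m}$ satisfies
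\begin{equation}\label{eqn:flat}
2v(QW_i^{\otimes m})\le\tfrac12v(\tr Q)+2m\omega_i .
\end{equation}
We first extend this to any constant $A\succeq0$ whose range lies in that of $P_i^{\otimes m}$. Let $a=\|A\|_F$ and $\gamma>0$. Let $Q_j$ be the spectral projector of $A$ for the interval $(ad^{-(j+1)\gamma},ad^{-j\gamma}]$. Then $\tr Q_j\le d^{2(j+1)\gamma}$ and
$$A\preceq a\sum_{j=0}^{J-1}d^{-j\gamma}Q_j+ad^{-J\gamma}I .$$
Apply (\ref{eqn:flat}) to each $Q_j$, take $J$ large, and let $\gamma\to0$. This gives
\begin{equation}\label{eqn:psd}
v(\la W_i^{\otimes m},AW_i^{\otimes m}\ra)\le v(A)+2m\omega_i .
\end{equation}

Next we show, by downward induction on $i$, that for every $m$ and every constant tensor $U$ in the range of $P_i^{\otimes m}\otimes\cdots\otimes P_k^{\otimes m}$,
\begin{equation}\label{eqn:ind}
v(\la U,W_i^{\otimes m}\otimes\cdots\otimes W_k^{\otimes m}\ra)\le v(U)+m(\omega_i+\cdots+\omega_k).
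\end{equation}
For $i=k+1$ the tensor is a scalar and there is nothing to prove. For $i\le k$, let $y=W_i^{\otimes m}$, let $z$ be the product of the remaining factors, and view $U$ as a matrix. The matrices $A=(UU^\top)^{1/2}$ and $B=(U^\top U)^{1/2}$ have the same Frobenius norm as $U$. The singular value decomposition of $U$ and (\ref{eqn:cs}) give
$$2v(y^\top Uz)\le v(y^\top Ay)+v(z^\top Bz).$$
Bound the first term by (\ref{eqn:psd}). Bound the second, which is $v(\la B,z\otimes z\ra)$, by the induction hypothesis with $2m$ in place of $m$. This proves (\ref{eqn:ind}). The lemma is the case $i=m=1$, $U=Z$. \hfill$\Box$

\medskip
The next lemma makes one mode flat and records the effect on $b$ and $p$.

\begin{lem}\label{lem:step}
Given a state, a mode $i$ and $\theta'>0$, there is a new state in which mode $i$ is $\theta'$-flat and the other modes are tensor powers of the old ones. Marking its numbers by primes, we have $\Delta:=h_i-h_i'\ge0$ and
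\begin{equation}\label{eqn:A}
b'\ge b-\frac{\Delta}{2\theta'} .
\end{equation}
If mode $i$ of the old state was $\theta$-flat for some $\theta\ge\theta'$, then also
\begin{equation}\label{eqn:B}
\frac\theta2(b-b')+p'-p\le\Big(\frac\theta{\theta'}-1\Big)\frac\Delta4+\tau .
\end{equation}
\end{lem}
\textbf{Proof of Lemma \ref{lem:step}.} Take $i=1$ and let $\sigma=Z_{(1)}Z_{(1)}^\top$, whose eigenvalues lie in $[0,1]$. Split the range of $P_1$ into the spectral subspaces of $\sigma$ for the intervals $(d^{-(j+1)\tau t},d^{-j\tau t}]$, $0\le j<J$, and for $[0,d^{-J\tau t}]$. This splits $Z(W_1,\ldots,W_k)$ into $J+1$ terms. On the last term $v$ is at most $\sum_iv(W_i)-J\tau t/2$, which is less than $v(Z(W_1,\ldots,W_k))$ when $J$ is large. So the projector $P$ onto one of the first $J$ subspaces satisfies
$$v(Z(PW_1,W_2,\ldots,W_k))\ge v(Z(W_1,\ldots,W_k)).$$
In particular $P$ is a filter for $(P_1,W_1)$ with $m=1$. Call its gain $g_0$ and its cost $e_0$. Put $\xi=PZ(\cdot,W_2,\ldots,W_k)$. By (\ref{eqn:cs}),
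\begin{equation}\label{eqn:xi}
v(\xi)\ge v(Z(W_1,\ldots,W_k))-v(W_1)+te_0/2 .
\end{equation}

Let $\psi\in[0,1]$ be the supremum of $g-\theta'e$ over all filters for $(P,\xi)$. Choose a filter $(m,Q)$ with $g-\theta'e\ge\max\{0,\psi-\tau\}$. This is possible because the trivial filter $(1,P)$ has $g=e=0$. Define the new state by $t'=mt$ and
$$P_1'=Q,\quad W_1'=Q\xi^{\otimes m},\qquad P_j'=P_j^{\otimes m},\quad W_j'=W_j^{\otimes m}\quad(j\ge2).$$
A filter for $(Q,W_1')$ is also a filter for $(P,\xi)$, with its gain increased by $g$ and its cost by $e$. By the choice of $Q$, the new first mode is therefore $\theta'$-flat. Clearly $\Delta=g_0+g$.

Since $T^{\otimes mt}(W_1',\ldots,W_k')=\|Q\xi^{\otimes m}\|^2$, we do have a state, and (\ref{eqn:xi}) yields
\begin{equation}\label{eqn:bnew}
b'\ge b+e_0/2-e/2 .
\end{equation}
As $e\le g/\theta'$, this proves (\ref{eqn:A}).

The eigenvalues of $\sigma$ on the range of $P$ differ by a factor of at most $d^{\tau t}$, and their sum is at most $\|Z\|_F^2$. Because $\|Z'\|_F^2=\tr(Q\sigma^{\otimes m})$, it follows that
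$$(\tr P)^m\,\|Z'\|_F^2\le d^{\tau tm}\,\|Z\|_F^{2m}\,\tr Q .$$
Thus $v(Z')/t'\le v(Z)/t-g/2+\tau/2$, and so $p'-p\le(g_0-g)/4+\tau/2$. Combining this with (\ref{eqn:bnew}),
$$\frac\theta2(b-b')+p'-p\le\frac{g_0-\theta e_0}4+\frac{\theta e-g}4+\frac\tau2 .$$
The first term is at most $\tau/4$ by $\theta$-flatness. The second is at most $(\theta/\theta'-1)g/4$. This proves (\ref{eqn:B}). \hfill$\Box$

\medskip\noindent
\textbf{Proof of the first inequality in Proposition \ref{prp:main}.} We lower the flatness parameter slowly to $2$. Let $\delta>0$, let $J\ge1$ be an integer, and put $\theta_j=2(1+\delta)^j$. Start from a state, numbered $J$, with $b_J\ge b^*-\tau$. For $j=J-1,\ldots,0$, obtain state $j$ from state $j+1$ by applying Lemma \ref{lem:step} with $\theta'=\theta_j$ to each mode in turn. All modes of state $j$ are then $\theta_j$-flat. Write $b_j,p_j$ for its numbers, and $\Delta_j$ for the decrease of $\sum_ih_i$ in this round. Note that $\sum_j\Delta_j\le k$.

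By (\ref{eqn:A}), $b^*-b_j\le\tau+\sum_{l=j}^{J-1}\Delta_l/(2\theta_l)$. Multiply by $\theta_j/2$ and average over $j<J$. Summing the geometric series shows that some $j_0<J$ satisfies
\begin{equation}\label{eqn:start}
\frac{\theta_{j_0}}2(b^*-b_{j_0})\le\theta_J\tau+\frac{k(1+\delta)}{4J\delta}.
\end{equation}

Put $\Phi_j=\frac12\theta_j(b^*-b_j)+p_j$. For $j<j_0$, all modes of state $j+1$ are $\theta_{j+1}$-flat. Using first $b_j\le b^*$, and then (\ref{eqn:B}) for each mode, we get
$$\Phi_j\le\frac{\theta_{j+1}}2(b^*-b_j)+p_j\le\Phi_{j+1}+\frac{\delta\Delta_j}4+k\tau .$$
Since $\theta_0=2$, Lemma \ref{lem:end} gives $\Phi_0\ge b^*-k\tau/4$. Together with (\ref{eqn:p}) and (\ref{eqn:start}), these bounds give
$$b^*\le v(R(T))+\frac{k(1+\delta)}{4J\delta}+\frac{k\delta}4+\{\theta_J+k(J+1)\}\tau .$$
The number $b^*$ does not depend on $\tau$, $J$ or $\delta$. Let $\tau\to0$, then $J\to\infty$, then $\delta\to0$. We obtain $b^*\le v(R(T))$. Since $v(R(T))$ is finite, this contradicts (\ref{eqn:bstar}). \hfill$\Box$

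\section*{Appendix B: Proofs of Theorems \ref{thm:rate}--\ref{thm:reg}}

In this appendix $C$ denotes constants that depend only on $k$.

\medskip\noindent
\textbf{Proof of Theorem \ref{thm:rate}.} Suppose first that $\lambda\ge S_\ell(E)$. Let $D=X-X_j\in\calM_{2r}$, $e_j=\|D\|_F$ and $Z=\Psi_\lambda(D+E)$. The optimality condition for (\ref{eqn:prox}) says that $G=D+E-Z$ satisfies $S_\ell(G)\le\lambda$ and $\la G,Z\ra=\lambda N_\ell(Z)$. As in the matrix case (Koltchinskii et al., 2011), this gives
$$\|Z-D\|_F^2=\la E-G,Z\ra+\la G-E,D\ra\le2\lambda N_\ell(D)\le2\lambda\rho e_j .$$
Put $B=2(1+\sqrt k)^2\lambda\rho$. The property of $H_r$ stated in Section 2.2 yields $e_{j+1}\le\sqrt{Be_j}\le(B+e_j)/2$. Hence $e_J\le B+2^{-J}\|X\|_F$. Also $\|X\|_F\le\|Y\|_F+\rho\|E\|$, by (\ref{eqn:dual}) and the identity $\|X\|_F^2=\la Y,X\ra-\la E,X\ra$.

If $S_\ell(E)\le\|Y\|_F$, consider the smallest $\lambda$ on the grid with $\lambda\ge S_\ell(E)$. Otherwise consider the zero tensor. In either case some candidate $X'$ in Step 2 has error
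$$e':=\|X'-X\|_F\le C\rho\{S_\ell(E)+2^{-J}\|Y\|_F\}.$$
Let $\hat e=\|\hat X-X\|_F$. Expanding $\|Y-\hat X\|_F^2\le\|Y-X'\|_F^2$ and using (\ref{eqn:dual}) gives $\hat e^2-e'^2\le2\rho\|E\|(\hat e+e')$. So $\hat e\le e'+2\rho\|E\|$. Proposition \ref{prp:main} and the choice of $J$ complete the proof. \hfill$\Box$

\medskip\noindent
\textbf{Proof of Theorem \ref{thm:oracle}.} Once Theorem \ref{thm:rate} supplies the initial value, the argument is the usual one for orthogonal iteration (Zhang and Xia, 2018; Luo et al., 2021). Let $\Pi_i$ project onto the column space of $X_{(i)}$. Since $(I-U_i)\hat X_{(i)}=0$, Theorem \ref{thm:rate} and (c2) give $\|(I-U_i)\Pi_i\|_\op\le1/2$. So $\|U_iu\|\ge\|u\|/2$ for $u$ in the range of $\Pi_i$.

Write the unfolding used in Step 3 as $M+N$, where $M$ comes from $X$ and $N$ from $E$. Counting fibers gives $\|N\|_\op\le r^{(k-2)/2}\|E\|$. As $M$ has rank at most $r$, we have $\|(I-V_i)(M+N)\|_\op\le\|N\|_\op$. Therefore
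$$\|(I-V_i)X_{(i)}\|_F\le2^{k-1}\|(I-V_i)M\|_F\le2^k\sqrt r\,\|N\|_\op\le2^kr^{(k-1)/2}\|E\| .$$
Finally,
$$\|\tilde X-X\|_F\le\sum_i\|(I-V_i)X_{(i)}\|_F+\|(V_1\otimes\cdots\otimes V_k)E\|_F ,$$
and the last term is at most $r^{(k-1)/2}\|E\|$. \hfill$\Box$

\medskip\noindent
\textbf{Proof of Theorem \ref{thm:reg}.} Let $D=X-X^{(j)}\in\calM_{2r}$. The input to $\hat X$ is $X+E_j$, where $E_j=(\calA^*\calA-I)D+\calA^*w$. For a rank-one tensor $U$ of norm one, the span of $D$ and $U$ lies in $\calM_{3r}$. Polarization and (c3) then give $|\la(\calA^*\calA-I)D,U\ra|\le\delta\|D\|_F$. Hence $\|E_j\|\le\delta\|D\|_F+\|\calA^*w\|$. By Theorem \ref{thm:rate},
$$\|X^{(j+1)}-X\|_F\le\tfrac12\|X^{(j)}-X\|_F+\Gamma\|\calA^*w\|+\zeta ,$$
and the result follows by induction. \hfill$\Box$

\section*{Appendix C: Proof of Theorem \ref{thm:orth}}

Constants may now depend on $\epsilon$ and $\kappa$, and $d$ is large. Let $\ell$ be the level given by Proposition \ref{prp:main} for $k=3$ and $\epsilon/2$, so that $S_\ell(E)\le Cd^{-\epsilon/2}$. We first give a test that recognizes accurate estimates. Say that a unit vector $u$ \emph{passes} if
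$$Y(u,u,u)\ge\tfrac12\qquad\mbox{and}\qquad\|Y(u,\cdot,\cdot)-Y(u,u,u)uu^\top\|_\op\le C_1\eta .$$

\begin{lem}\label{lem:local}
The following hold for suitable constants $C_1$ and $C_2$.
\begin{itemize}
\item[(i)] Start from a unit vector within $1/(8\kappa)$ of $a_i$ or $-a_i$. Then $\lceil\log_2(1/\eta)\rceil$ steps of $u\mapsto Y(\cdot,u,u)/\|Y(\cdot,u,u)\|$ produce a vector that is within $9\eta$ of $a_i$ and passes.
\item[(ii)] Every vector that passes is within $\nu:=C_2\eta$ of some $a_i$.
\end{itemize}
\end{lem}
\textbf{Proof of Lemma \ref{lem:local}.} The iteration ignores the sign of $u$, so let $s=\|u-a_i\|\le1/(8\kappa)$. Then $Y(\cdot,u,u)=\mu_i\la u,a_i\ra^2a_i+z$, where $\|z\|\le\kappa s^2+\eta$ and $\mu_i\la u,a_i\ra^2\ge1/2$. The next error is at most $4(\kappa s^2+\eta)\le s/2+4\eta$, which is again at most $1/(8\kappa)$. So the final error is at most $9\eta$. At that point $\|Y(u,\cdot,\cdot)-\mu_ia_ia_i^\top\|_\op\le(9\kappa+1)\eta$, and $u$ passes if $C_1$ is large enough.

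Conversely, suppose $u$ passes. Then the matrix $X(u,\cdot,\cdot)=\sum_j\mu_j\la u,a_j\ra a_ja_j^\top$ is within $(C_1+1)\eta$ of $Y(u,u,u)uu^\top$ in operator norm. Its largest eigenvalue is therefore positive and simple, with some $a_i$ as eigenvector, and $\la u,a_i\ra>0$. The Davis--Kahan theorem gives (ii). \hfill$\Box$

\medskip\noindent
\textbf{Proof of Theorem \ref{thm:orth}.} Suppose we have found unit vectors $\hat a_j$, $j\in\mathcal I$, with $\|\hat a_j-a_j\|\le\nu$. Suppose $m=r-|\mathcal I|\ge1$ components remain, and write $X'=\sum_{i\notin\mathcal I}\mu_ia_i^{\otimes3}$. We show how to find one more.

Let $K'\subseteq K_\ell$ be defined by the further semidefinite constraints
$$L\big((\nu^2-\la x_1,\hat a_j\ra^2)f^2\big)\ge0\qquad\mbox{for all $j\in\mathcal I$ and all linear $f$}.$$
The set $K'$ is convex and symmetric. It contains $a_i^{\otimes3}$ for $i\notin\mathcal I$, because $|\la a_i,\hat a_j\ra|\le\nu$.

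For $j\in\mathcal I$, the function $2\la x_1,\hat a_j\ra^2+2\nu^2-\la x_1,a_j\ra^2$ is a sum of squares on the sphere. So the constraints imply $L(\la x_1,a_j\ra^2\la x_2,a_j\ra^2)\le4\nu^2L(\la x_2,a_j\ra^2)$. By the Cauchy--Schwarz inequality, every $Z\in K'$ then satisfies
$$\la X-X',Z\ra\le2\kappa\nu\sum_{j\in\mathcal I}\big\{L(\la x_2,a_j\ra^2)\,L(\la x_3,a_j\ra^2)\big\}^{1/2}\le2\kappa\nu .$$
This bound does not grow with $|\mathcal I|$.

The algorithm computes the Euclidean projection $\hat Z$ of $Y$ onto the convex set
$$\{Z\in\kappa mK':\ \|Z_{(2)}\|_\op\le\kappa,\ \|Z_{(3)}\|_\op\le\kappa\},$$
which contains $X'$. We have
$$\|\hat Z-X'\|_F^2\le\la Y-X',\hat Z-X'\ra\le2\kappa m\{S_\ell(E)+2\kappa\nu\}\le Cmd^{-\epsilon/2}.$$
Fix a small constant $\alpha>0$, depending on $\kappa$. Since the $m$ remaining components are orthonormal, for large $d$ some $i\notin\mathcal I$ satisfies $\|\hat Z(a_i,\cdot,\cdot)-\mu_ia_ia_i^\top\|_F\le\alpha$.

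Next draw $g\sim N(0,I_d)$ and write $g=\la g,a_i\ra a_i+g'$, where the two parts are independent. The matrix $\hat Z(g',\cdot,\cdot)$ is a Gaussian series with variance parameter at most $\max\{\|\hat Z_{(2)}\|_\op^2,\|\hat Z_{(3)}\|_\op^2\}\le\kappa^2$. By Tropp (2012, Theorem 1.5), its operator norm exceeds $s$ with probability at most $2d\exp\{-s^2/(2\kappa^2)\}$. Take $s=\kappa\sqrt{2\log(4d)}$. With probability at least $d^{-C}$, this norm is at most $s$ and also $\la g,a_i\ra\ge s/\alpha$. On that event
$$\big\|\hat Z(g,\cdot,\cdot)/\la g,a_i\ra-\mu_ia_ia_i^\top\big\|_\op\le2\alpha .$$
If $\alpha$ is small enough, the leading left singular vector of $\hat Z(g,\cdot,\cdot)$ is then within $1/(8\kappa)$ of $a_i$ or $-a_i$.

The algorithm refines this singular vector as in Lemma \ref{lem:local}(i). It accepts the result $u$ if $u$ passes and $|\la u,\hat a_j\ra|\le1/2$ for all $j\in\mathcal I$. By part (i) of the lemma, each trial is accepted with probability at least $d^{-C}$. By part (ii), any accepted vector is within $\nu$ of a component outside $\mathcal I$, so the induction continues with the same $\nu$. Allowing $d^{C+1}$ trials for each of the $r\le d$ components makes the total failure probability at most $de^{-d}\le1/d$. \hfill$\Box$

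\section*{References}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}\small
\item Anandkumar, A., Ge, R., Hsu, D., Kakade, S. M. and Telgarsky, M. (2014). Tensor decompositions for learning latent variable models. \emph{Journal of Machine Learning Research}, 15.
\item Barak, B. and Moitra, A. (2016). Noisy tensor completion via the sum-of-squares hierarchy. \emph{COLT}.
\item Bhattiprolu, V., Ghosh, M., Guruswami, V., Lee, E. and Tulsiani, M. (2017). Weak decoupling, polynomial folds and approximate optimization over the sphere. \emph{FOCS}.
\item Bunea, F., She, Y. and Wegkamp, M. H. (2011). Optimal selection of reduced rank estimators of high-dimensional matrices. \emph{Annals of Statistics}, 39.
\item De Lathauwer, L., De Moor, B. and Vandewalle, J. (2000). A multilinear singular value decomposition. \emph{SIAM Journal on Matrix Analysis and Applications}, 21.
\item Guo, N., Yao, P. and Zhou, H. (2026). Exact multiplicativity under conjugate pairing: QMA($k$) parallel repetition, channel norms, and entanglement. arXiv:2612.47141.
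\item Hayden, P. and Winter, A. (2008). Counterexamples to the maximal $p$-norm multiplicativity conjecture for all $p>1$. \emph{Communications in Mathematical Physics}, 284.
\item He, S., Li, Z. and Zhang, S. (2010). Approximation algorithms for homogeneous polynomial optimization with quadratic constraints. \emph{Mathematical Programming}, 125.
\item Hillar, C. J. and Lim, L.-H. (2013). Most tensor problems are NP-hard. \emph{Journal of the ACM}, 60.
\item Hopkins, S. B., Kothari, P. K., Potechin, A., Raghavendra, P., Schramm, T. and Steurer, D. (2017). The power of sum-of-squares for detecting hidden structures. \emph{FOCS}.
\item Hopkins, S. B., Shi, J. and Steurer, D. (2015). Tensor principal component analysis via sum-of-squares proofs. \emph{COLT}.
\item Hopkins, S. B. and Tiegel, S. (2026). Algorithms with polynomially-improved approximation factors for the $2\to q$ norm, and applications. arXiv:2605.25303.
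\item Hsieh, J.-T., Kothari, P. K., Pesenti, L. and Trevisan, L. (2024). New SDP roundings and certifiable approximation for cubic optimization. \emph{SODA}.
\item Koltchinskii, V., Lounici, K. and Tsybakov, A. B. (2011). Nuclear-norm penalization and optimal rates for noisy low-rank matrix completion. \emph{Annals of Statistics}, 39.
\item Kunisky, D., Wein, A. S. and Bandeira, A. S. (2019). Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. arXiv:1907.11636.
\item Luo, Y., Raskutti, G., Yuan, M. and Zhang, A. R. (2021). A sharp blockwise tensor perturbation bound for orthogonal iteration. \emph{Journal of Machine Learning Research}, 22.
\item Luo, Y. and Zhang, A. R. (2024). Tensor-on-tensor regression: Riemannian optimization, over-parameterization, statistical-computational gap and their interplay. \emph{Annals of Statistics}, 52.
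\item Ma, T., Shi, J. and Steurer, D. (2016). Polynomial-time tensor decompositions with sum-of-squares. \emph{FOCS}.
\item Marshall, M. (2008). \emph{Positive Polynomials and Sums of Squares}. American Mathematical Society.
\item Montanari, A. and Richard, E. (2014). A statistical model for tensor PCA. \emph{NeurIPS}.
\item Mu, C., Hsu, D. and Goldfarb, D. (2017). Greedy approaches to symmetric orthogonal tensor decomposition. \emph{SIAM Journal on Matrix Analysis and Applications}, 38.
\item Rauhut, H., Schneider, R. and Stojanac, \v Z. (2017). Low rank tensor recovery via iterative hard thresholding. \emph{Linear Algebra and its Applications}, 523.
\item Schramm, T. and Steurer, D. (2017). Fast and robust tensor decomposition with applications to dictionary learning. \emph{COLT}.
\item Tropp, J. A. (2012). User-friendly tail bounds for sums of random matrices. \emph{Foundations of Computational Mathematics}, 12.
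\item Wang, Y. and Anandkumar, A. (2016). Online and differentially-private tensor decomposition. \emph{NeurIPS}.
\item Zhang, A. and Xia, D. (2018). Tensor SVD: statistical and computational limits. \emph{IEEE Transactions on Information Theory}, 64.
\end{list}

\end{document}
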